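\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A semi-classical K.A.M. theorem for all times:\\
localization of the quantum kicked rotor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantized standard map with kick strength $K$. If the classical
map has one K.A.M. circle, we prove that for almost every small $\hbar$ the
eigenvectors form a basis of exponentially localized states, and that all
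Sobolev norms stay bounded for all times. For $K$ below an absolute constant
this holds for almost every $\hbar>0$. For every $K$ outside a countable set,
however large, it holds for almost every $\hbar$ in an open dense set.
\end{abstract}

\section{Introduction}

\subsection{Quasimodes and perpetual stability}

The semi-classical versions of the K.A.M. theorem attach quasimodes to
invariant tori \cite{CdV,La,Po}. Roy \cite{Roy} does this for perturbations
whose size is any positive power of $\hbar$, by a normal form in the
non-resonant region. Quasimodes need not be close to eigenvectors \cite{Ar},
although partial information is available for almost every perturbation
\cite{GH}, and they control the evolution only for a finite time. They
therefore miss the best known consequence of the classical theorem: invariant
curves confine \emph{every} trajectory \emph{forever}. We prove the quantum
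counterpart of this statement for the basic example.

Let $\T=\R/2\pi\Z$. The \emph{standard map} of $\T\times\R$ is
\[
(x,\xi)\longmapsto(x+\xi+K\sin x,\ \xi+K\sin x).
\]
By a \emph{K.A.M. circle} we mean an invariant curve
$\theta\mapsto(f(\theta),f(\theta)-f(\theta-\omega))$, where $\omega/2\pi$ is
diophantine and $f$ is a $C^\infty$ diffeomorphism of $\R$ with
$f(\theta+2\pi)=f(\theta)+2\pi$ and
\begin{equation}\label{circle}
f(\theta+\omega)-2f(\theta)+f(\theta-\omega)=K\sin f(\theta).
\end{equation}
If such a circle exists, $\xi$ is bounded on every orbit. There is one for
small $K$ \cite{LM} and for $K=0.9716$ \cite{FHL}. There is none for $K>4/3$
\cite{Ma}, and for large $K$ one observes a diffusive growth of $\xi$.

The quantized map is the \emph{kicked rotor}, the unitary operator
\begin{equation}\label{rotor}
U=e^{-i\hbar(N+\vartheta)^2/2}\,e^{-i(K/\hbar)\cos x},\qquad N=-i\partial_x,
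\end{equation}
on $L^2(\T)$. Here $\vartheta\in\R$ is the quasi-momentum, and the usual rotor
is $\vartheta=0$. We say that $U$ is \textbf{localized} if both of the
following hold.
\begin{itemize}
\item[(L1)] $\sup_{t\in\Z}\|U^t\|_{H^s\to H^s}<\infty$ for every $s\ge0$.
\item[(L2)] There are $\gamma>0$ and an orthonormal basis of eigenvectors
$\psi$ of $U$ whose Fourier coefficients satisfy
$|\psi_n|\le C_\psi e^{-\gamma|n|}$.
\end{itemize}
Since the work of Casati, Chirikov, Izrailev and Ford \cite{CCIF}, localization
has been conjectured for every $K$ and typical $\hbar$; see \cite{FGP,Be}. Some
values of $\hbar$ must be excluded, even when K.A.M. circles exist. The energy
grows quadratically at the \emph{quantum resonances} $\hbar\in4\pi\mathbb Q$
\cite{IS}, and non-recurrent behaviour persists for suitable irrational
$\hbar/4\pi$ \cite{CG}. Our main result is the following.

\begin{thm}\label{main}
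For each $K\in\R$ there is an open set $\mathcal O_K\subset(0,\infty)$ such
that, for every $\vartheta$, the operator \eqref{rotor} is localized for almost
every $\hbar\in\mathcal O_K$. These sets have the following properties.
\begin{itemize}
\item[(i)] If the standard map has a K.A.M. circle, then
$\mathcal O_K\supset(0,\hbar_0)$ for some $\hbar_0>0$.
\item[(ii)] There is $K_1>0$ such that $\mathcal O_K=(0,\infty)$ for
$|K|\le K_1$.
\item[(iii)] For every $K$ outside a countable set, $\mathcal O_K$ is dense in
$(0,\infty)$.
\end{itemize}
\end{thm}

Part (i) is a semi-classical K.A.M. theorem for true eigenvectors and infinite
times. Part (ii) proves the conjecture for small $K$, with a threshold
independent of $\hbar$. Part (iii) reaches the chaotic regime: for arbitrarily
large $K$, localization holds on a set of positive measure in every interval of
values of $\hbar$. We do not prove that $\mathcal O_K$ has full measure for
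large $K$, so the conjecture remains open in that generality.

\subsection{A result by Bourgain}

Up to a scalar factor, \eqref{rotor} belongs to the family
\begin{equation}\label{family}
U(\alpha,\beta,\kappa)=e^{-i(\alpha N^2+\beta N)}e^{-i\kappa\cos x},
\end{equation}
with $\alpha=\hbar/2$, $\beta=\hbar\vartheta$ and $\kappa=K/\hbar$. The closest
earlier result is the following one, from \cite{B1}. It is not used below.

\begin{thm}[Bourgain]
If $\kappa$ is sufficiently small, then for $(\alpha,\beta)$ outside a set of
small measure, $U(\alpha,\beta,\kappa)$ has pure point spectrum with
exponentially decaying eigenvectors, and smooth initial states have bounded
energy.
\end{thm}

The hypothesis means $|K|\ll\hbar$. It excludes the semi-classical limit at any
fixed $K\neq0$, and also the regime of large kicks. In Theorem \ref{main},
$\kappa$ can be arbitrarily large, the excluded set has measure zero in
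$\mathcal O_K$, and $\vartheta$ is prescribed. To our knowledge, no
localization theorem for \eqref{rotor} was available for large $\kappa$. For
the related Schr\"odinger operator over the skew shift, Bourgain \cite{B2}
obtained some point spectrum at weak coupling, for a small set of frequencies
of positive measure.

\subsection{Barriers and normal forms}

Our substitute for an invariant curve is a \emph{barrier}: a projector that
almost commutes with $U$, vanishes below a finite interval of momenta and is
the identity above it. The proof has three steps.

First, normal forms produce barriers whose leakage is smaller than any power of
their thickness. Near a K.A.M. circle the small parameter is $\hbar$. At a
quantum resonance it is $\beta$, and the normal form is adiabatic. It requires
the resonant bands to be disjoint, which we prove for prime denominators and
all but a discrete set of $\kappa$.

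Second, a Newton step turns four barriers into a single much better one. The
small divisors are controlled because states at different momenta move at
different speeds when $\beta$ varies. This step needs no arithmetic condition
on $\alpha$, which is why $\mathcal O_K$ is open.

Third, barriers at all scales imply localization for almost every $\hbar$.

Several ideas come from elsewhere. K.A.M. curves were studied as quantum
barriers in \cite{GRR}, and the distance to a resonance serves as a Planck
constant in \cite{FGR}. The adiabatic iteration is standard \cite{Ne}.
Decoupling by sparse barriers goes back to \cite{SS}, and the use of a
parameter to separate dense point spectra to \cite{Ho}. The last step follows
the pattern of multi-scale analysis \cite{FS,DK}.

\subsection{Plan of the paper}

Section \ref{sec:bar} introduces barriers and a finite-scale condition on
$(\alpha,\kappa)$, called admissibility. Section \ref{sec:nf} verifies it by
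normal forms. Section \ref{sec:it} carries out the iteration. Section
\ref{sec:loc} deduces localization and proves Theorem \ref{main}.

\section{Barriers on the momentum lattice}\label{sec:bar}

\subsection{Truncations and their spectra}

We identify $L^2(\T)$ with $\ell^2(\Z)$ through the Fourier basis $(e_n)$.
Intervals of momenta are intervals of integers, and $\one_I$ is the projector
on $\ell^2(I)$. We write $U$ for \eqref{family} and $T$ for multiplication by
$\cos x$. For finite $I$, the \textbf{truncation}
\[
U_I=e^{-i(\alpha N^2+\beta N)}e^{-i\kappa\one_IT\one_I}
\]
is unitary on $\ell^2(I)$. Translations of momentum act by
\begin{equation}\label{cov}
e^{-imx}\,U(\alpha,\beta,\kappa)\,e^{imx}
=e^{-i(\alpha m^2+\beta m)}\,U(\alpha,\beta+2\alpha m,\kappa),
\end{equation}
and likewise for the truncations.

\begin{lem}\label{local}
Let $r\ge6|\kappa|$. If $\dist(I,J)>r$, then $\|\one_IU\one_J\|\le e^{-r/2}$.
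If $\supp u$ is at distance $>r$ from $\Z\setminus I$, then
$\|(U-U_I)u\|\le2e^{-r/2}\|u\|$.
\end{lem}

\begin{proof}
The operator $T$ has norm $1$ and couples only neighbouring sites. In the
exponential series only the terms of order $j>r$ contribute, and
$\sum_{j>r}|\kappa|^j/j!\le e^{e|\kappa|-r}\le e^{-r/2}$.
\end{proof}

\begin{lem}\label{sep}
\emph{(a)} Fix $\alpha,\kappa$, an integer $L\ge2$ and $0<\eta<1$. There is a
set $\mathcal W(L,\eta)\subset\T$, a union of at most $2L^7$ arcs of length at
most $\pi\eta$, such that for $\beta\notin\mathcal W(L,\eta)$ and all disjoint
intervals $J,J'\subset[0,L)$,
\[
\dist(\sigma(U_J),\sigma(U_{J'}))\ge\eta .
\]
\emph{(b)} Fix $K,\vartheta$ in \eqref{rotor}. For almost every $\hbar>0$, all
sufficiently large powers of two $m$, and all intervals
$J'\subset\{5m\le|n|\le25m\}$,
\[
\dist(\sigma(U_{[-4m,4m]}),\sigma(U_{J'}))\ge m^{-5}.
\]
\end{lem}

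\begin{proof}
An analytic family of unitary matrices in one real parameter has analytic
eigenvalues $e^{-i\varphi}$ and analytic unit eigenvectors $v$
\cite[Ch.~II]{Ka}.

(a) For $U_J$ we have $\partial_\beta\varphi=\langle Nv,v\rangle$, which lies
in the convex hull of $J$. The difference between an eigenphase of $U_J$ and
one of $U_{J'}$ is thus monotone, with speed between $1$ and $L$. For
$0\le\beta\le2\pi$ it comes within $\pi\eta/2$ of $2\pi\Z$ on at most $L+2$
intervals, each of length at most $\pi\eta$. There are at most $L^4$ pairs
$(J,J')$, and at most $L^2$ pairs of eigenphases for each.

(b) Restrict $\hbar$ to a compact subinterval of $(0,\infty)$. Now
$\partial_\hbar\varphi=\frac12\langle(N+\vartheta)^2v,v\rangle+O(1)$, so the
relevant differences have speed comparable to $m^2$. Each is within $2m^{-5}$
of $2\pi\Z$ on a set of measure $O(m^{-5})$. There are $O(m^2)$ intervals $J'$
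and $O(m^2)$ pairs of eigenphases for each. The Borel--Cantelli lemma applies.
\end{proof}

\subsection{Barriers and blocks}

\begin{defn}
A \textbf{$\delta$-barrier in} $[a,b)$ is an orthogonal projector $P$ such that
\[
\one_{[b,\infty)}\le P\le\one_{[a,\infty)},\qquad\|[U,P]\|\le\delta .
\]
\end{defn}

Approximate versions of these properties are enough, at a small cost.

\begin{lem}\label{round}
Let $I=[a,b)$ have $L$ sites, and let $A$ be bounded and self-adjoint with
\[
\|[U,A]\|+\|A\one_{(-\infty,a)}\|+\|(1-A)\one_{[b,\infty)}\|\le\delta .
\]
Then $I$ contains a $10L\delta$-barrier.
\end{lem}

\begin{proof}
The operator $A'=\one_IA\one_I+\one_{[b,\infty)}$ satisfies
$\|A-A'\|\le2\delta$, so $\|[U,A']\|\le5\delta$. It has at most $L$ eigenvalues
in $(0,1)$. Hence some open interval in $(0,1)$ of length $1/(L+1)$ is free of
spectrum. Let $c$ be its midpoint and $P$ the spectral projector of $A'$ on
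$(c,\infty)$. Then $\one_{[b,\infty)}\le P\le\one_{[a,\infty)}$ and
\[
P^\perp UP=\int_0^\infty e^{t(A'-c)}P^\perp[U,A']Pe^{-t(A'-c)}\,dt .
\]
This has norm at most $5(L+1)\delta$. The same argument bounds $PUP^\perp$.
\end{proof}

If $P\ge P'$ are $\delta$-barriers in disjoint intervals, we call the finite
rank projector $B=P-P'$ the \textbf{block} between them.

\begin{lem}\label{block}
If $\delta\le1/4$, there is a unitary operator $V_B$ on the range of $B$,
extended by zero, such that
\begin{equation}\label{VB}
\|BUB-V_B\|\le4\delta^2,\qquad\|UB-V_B\|\le4\delta,\qquad\|BU-V_B\|\le4\delta .
\end{equation}
If the range of $B$ is supported at distance $>r\ge6|\kappa|$ from
$\Z\setminus I$, then each eigenvalue of $V_B$ on this range is within
$4\delta+2e^{-r/2}$ of $\sigma(U_I)$.
\end{lem}

\begin{proof}
Since $\|[U,B]\|\le2\delta$, we have $(1-4\delta^2)B\le(BUB)^*BUB\le B$. Take
for $V_B$ the unitary factor in the polar decomposition of $BUB$. This gives
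\eqref{VB}. By Lemma \ref{local}, an eigenvector of $V_B$ is a quasimode of the
unitary matrix $U_I$ with the stated error.
\end{proof}

We shall also use the following fact. Let $V,V'$ be unitary matrices of size at
most $d$ whose spectra are at distance at least $\eta$. Then the
\textbf{homological equation} $VX-XV'=E$ has a unique solution, and
\begin{equation}\label{hom}
\|X\|\le\sqrt d\,\eta^{-1}\|E\| .
\end{equation}
To see this, use eigenbases and the Hilbert--Schmidt norm.

\subsection{Admissible parameters}

Let $L_*$ be a large absolute integer, to be fixed in Section \ref{sec:it}.

\begin{defn}\label{adm}
The pair $(\alpha,\kappa)$ is \textbf{admissible} if there are an integer
$L_0>\max(L_*,6|\kappa|)$, a number $\delta<L_0^{-100}$ and an arc of $\T$ of
length $L_0^{-1/5}$ such that, for every $\beta$ in this arc, $[0,L_0)$
contains a $\delta$-barrier.
\end{defn}

\begin{lem}\label{open}
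\emph{(a)} The admissible pairs form an open set. It contains all pairs with
$|\kappa|<\kappa_*$, where $\kappa_*>0$ is absolute.

\emph{(b)} Let $\varepsilon$ be smaller than an absolute constant, and
$|\kappa|\le\varepsilon^{-2}$. Suppose that for every $\beta$ in an arc of
length $\varepsilon$ there is an orthogonal projector $A$ with
\[
\|[U,A]\|+\|A\one_{n<-\varepsilon^{-2}}\|+\|(1-A)\one_{n>\varepsilon^{-2}}\|
\le\varepsilon^{600}.
\]
Then $(\alpha,\kappa)$ is admissible.
\end{lem}

\begin{proof}
(a) We have
$U(\alpha',\beta,\kappa')=e^{-i(\alpha'-\alpha)N^2}Ue^{-i(\kappa'-\kappa)T}$.
A barrier $P$ in $[0,L_0)$ is diagonal outside this interval. Changing the
parameters therefore increases $\|[U,P]\|$ by at most
$2L_0^2|\alpha'-\alpha|+2|\kappa'-\kappa|$. Moreover, $\one_{[0,\infty)}$ is
always a $|\kappa|$-barrier.

(b) Apply Lemma \ref{round}, translate by \eqref{cov}, and take
$L_0=\lceil\varepsilon^{-5}\rceil$.
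\end{proof}

\section{Semi-classical normal forms}\label{sec:nf}

\subsection{Normal form near a K.A.M. circle}

\begin{prop}\label{kam}
If the standard map has a K.A.M. circle, then $(\hbar/2,K/\hbar)$ is admissible
for $0<\hbar<\hbar_0$. The number $\hbar_0$ can be chosen uniformly when
$\omega$ is fixed, $K$ is bounded, and $f'$, $1/f'$ are bounded in $C^\infty$.
\end{prop}

\begin{proof}
\emph{Straightening the circle.} Define $\phi$ by
$\phi'(f(\theta))=f(\theta)-f(\theta-\omega)$. Then $\phi(x)=\xi_0x+S(x)$ with
$S$ periodic. Take $\vartheta=\xi_0/\hbar+s$ with $0\le s\le1$, so that
$\beta=\hbar\vartheta$ describes an arc of length $\hbar$. All estimates will
be uniform in $s$. Multiplication by $e^{i\vartheta x}$ turns \eqref{rotor}
into $e^{i\hbar\partial_x^2/2}e^{-iK\cos x/\hbar}$, acting on functions with
$u(x+2\pi)=e^{2\pi i\vartheta}u(x)$. This space has the orthonormal basis
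\[
v_m(x)=(2\pi f'(\theta))^{-1/2}e^{i\phi(x)/\hbar}e^{i(m+s)\theta},
\qquad x=f(\theta),\quad m\in\Z .
\]

Solve $\partial_t\phi_t+\frac12(\partial_x\phi_t)^2=0$ with
$\phi_0=\phi-K\cos x$. By \eqref{circle}, the characteristics are
\[
y_t(\theta)=(1-t)f(\theta)+tf(\theta+\omega).
\]
Since $j_t=\partial_\theta y_t>0$, the solution is smooth for $0\le t\le1$.
Moreover $\phi_1-\phi$ is constant, by invariance of the circle. The
substitution $u(t,y_t(\theta))=e^{i\phi_t(y_t(\theta))/\hbar}j_t^{-1/2}a(t,\theta)$
transforms $i\partial_tu=-\frac\hbar2\partial_x^2u$ exactly into
\[
i\partial_ta=\hbar Q_ta,\qquad
Q_t=-\tfrac12\bigl(j_t^{-1/2}\partial_\theta\,j_t^{-1/2}\bigr)^2 .
\]
Let $\mathcal V(t,t')$ be the propagator of this equation. In the basis
$(v_m)$, up to a scalar factor,
\[
U=\Lambda\,\mathcal V(1,0),\qquad\Lambda=\diag(e^{-im\omega}).
\]

\emph{Classes of operators.} We use the Sobolev norms with weights
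$\langle m\rangle^\sigma$. Let $\mathcal B$ be the class of families uniformly
bounded from $H^\sigma$ to $H^{\sigma-2}$ for every real $\sigma$. Let
$\mathcal S$ be the class of families with matrix elements
$O((\langle m\rangle\langle m'\rangle)^{-k})$ for every $k$, uniformly. Both
classes are stable under adjoints, and
$\mathcal{BS},\mathcal{SB}\subset\mathcal S\subset\mathcal B$.

The operator $Q_t$ is elliptic and commutes with its own powers, so a solution
satisfies $|\frac d{dt}\|(1+Q_t)^ka\||\le C_k\|a\|_{H^{2k}}$. By Gronwall's
lemma, interpolation and duality, $\mathcal V(t,t')$ is uniformly bounded on
every $H^\sigma$.

Let $P_0$ project on the $v_m$ with $m\ge0$. The matrix elements of $Q_t$ are
$O(\langle m\rangle^2\langle m-m'\rangle^{-k})$ for every $k$. Those of
$[Q_t,P_0]$ vanish unless $|m-m'|=|m|+|m'|$. Thus $[Q_t,P_0]\in\mathcal S$.
Duhamel's formula shows that $U_1=U$ satisfies, with $k=1$,
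\begin{equation}\label{ind}
U_k\in\Lambda+\hbar\mathcal B,\qquad[U_k,P_0]\in\hbar^k\mathcal S .
\end{equation}

\emph{Iteration.} Suppose that a unitary $U_k$ satisfies \eqref{ind}. Solve
$[\Lambda,X]=-P_0^\perp U_kP_0$ with $X=P_0^\perp XP_0$. The divisors are
$e^{-im\omega}-e^{-im'\omega}$ with $m\ne m'$, so the diophantine condition
gives $X\in\hbar^k\mathcal S$. With $G_k=X-X^*$,
\[
U_{k+1}:=e^{-G_k}U_ke^{G_k}\in U_k+[\Lambda,G_k]+\hbar^{k+1}\mathcal S .
\]
Hence $E=P_0^\perp U_{k+1}P_0$ belongs to $\hbar^{k+1}\mathcal S$. The other
corner $E'=P_0U_{k+1}P_0^\perp$ belongs to $\hbar^k\mathcal S$, and unitarity
gives
\[
P_0U_{k+1}^*E'+E^*U_{k+1}P_0^\perp=0 .
\]
It follows that $\Lambda^*E'\in\hbar^{k+1}\mathcal S$. This proves \eqref{ind}
for $k+1$.

Set $Y=e^{G_1}\cdots e^{G_{k-1}}$ and $A=YP_0Y^*$. Then
$\|[U,A]\|=O(\hbar^k)$ and $A-P_0\in\hbar\mathcal S$.

\emph{Position of the barrier.} The scalar product of $v_m$ with
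$e^{i(n+\vartheta)x}$ is an integral over $\T$ with phase
$S(x)/\hbar+(m+s)f^{-1}(x)-(n+s)x$. If $n<-\hbar^{-2}$ and $m\ge-\hbar^{-1}$,
the derivative of this phase is at least $c(|m|+|n|)$, and its higher
derivatives are $O(|m|+|n|)$. The integral is therefore
$O((|m|+|n|)^{-\infty})$. On the span of the $v_m$ with $m<-\hbar^{-1}$, the
operator $A$ coincides with $A-P_0$ and is $O(\hbar^\infty)$. Hence
$\|A\one_{n<-\hbar^{-2}}\|=O(\hbar^\infty)$, and similarly
$\|(1-A)\one_{n>\hbar^{-2}}\|=O(\hbar^\infty)$. Take $k=601$ and apply Lemma
\ref{open}(b) with $\varepsilon=\hbar$. All constants depend only on the data
listed in the statement.
\end{proof}

\subsection{Geometry of quantum resonances}

Let $q$ be an odd prime, $p$ an integer not divisible by $q$, and
$\alpha=2\pi p/q$. Put $\zeta=e^{2\pi i/q}$, and let $a$ be the inverse of $4p$
modulo $q$. Completing the square gives
\[
\zeta^{-pn^2}=g\sum_{j\in\Z/q\Z}\zeta^{aj^2}\zeta^{jn},
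\qquad g=\frac1q\sum_{l\in\Z/q\Z}\zeta^{-pl^2}\ne0 .
\]
The operator $\zeta^{jN}$ is the translation by $2\pi j/q$. Therefore
$W=U(\alpha,0,\kappa)$ acts on the vector $(u(x+2\pi j/q))_j$ by the unitary
matrix $F\Delta(w)$, where $w=\kappa(\cos x,\sin x)$ and
\[
F_{jl}=g\,\zeta^{a(j-l)^2},\qquad\Delta(w)=\diag(e^{-iw\cdot\nu_j}),\qquad
\nu_j=\bigl(\cos\tfrac{2\pi j}q,-\sin\tfrac{2\pi j}q\bigr).
\]
Up to invertible diagonal factors and a permutation, $F$ is the Fourier matrix
of $\Z/q\Z$. Since $q$ is prime, the uncertainty principle of \cite{Tao}, a
consequence of Chebotarev's theorem on its minors, states that
\begin{equation}\label{unc}
\#\supp u+\#\supp Fu\ge q+1\qquad(u\in\C^q,\ u\ne0).
\end{equation}

\begin{prop}\label{simple}
There is a discrete set $\mathcal E_{p,q}\subset\R$ such that, for
$\kappa\notin\mathcal E_{p,q}$, the matrix $F\Delta(\kappa\cos x,\kappa\sin x)$
has simple spectrum for every real $x$.
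\end{prop}

\begin{proof}
We allow complex $w$ and consider the closed analytic set
\[
\Sigma=\{(w,z)\in\C^2\times\C:\ \dim\ker(F\Delta(w)-z)\ge2\}.
\]
We claim that $\operatorname{Im}w$ is bounded on $\Sigma$. At a point of
$\Sigma$ we have $z\ne0$, and the system
\[
(Fu)_j=d_ju_j,\qquad d_j=ze^{iw\cdot\nu_j},
\]
has a space of solutions of dimension at least two. Suppose that
$|\operatorname{Im}w|\to\infty$ along a sequence in $\Sigma$. After extraction,
each $d_j$ converges in $\C\cup\{\infty\}$. Now
$\log|d_j|=\log|z|-\operatorname{Im}w\cdot\nu_j$, and no three of the $\nu_j$
are collinear. So at most two of the limits are finite and non-zero. Choose
distinct indices $j_1,j_2$ such that all the other limits are $0$ or $\infty$.

At each point of the sequence take a unit solution with $u_{j_1}=0$, hence also
$(Fu)_{j_1}=0$, and pass to a limit $u$. For $j\ne j_1,j_2$, one of $u_j$ and
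$(Fu)_j$ vanishes. The left side of \eqref{unc} is then at most $(q-2)+2=q$.
This contradiction proves the claim.

Since $|z|\le\|\Delta(w)\|$, the coordinate $z$ is also bounded on $\Sigma$.
The holomorphic function $\exp(-w_1^2-w_2^2)$ has modulus
$\exp(|\operatorname{Im}w|^2-|\operatorname{Re}w|^2)$, so it tends to zero at
infinity on $\Sigma$. On each irreducible component its modulus attains a
maximum, and the function is therefore a non-zero constant there. Each
component is thus compact, and a compact irreducible analytic subset of $\C^3$
is a point. Hence $\Sigma$ meets every bounded set in finitely many points.

For real $w$ the matrix $F\Delta(w)$ is unitary, so its algebraic and geometric
multiplicities agree. Take for $\mathcal E_{p,q}$ the numbers $\pm|w|$ with
$(w,z)\in\Sigma$ and $w$ real.
\end{proof}

\subsection{Normal form at a quantum resonance}

\begin{prop}\label{res}
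If $\kappa\notin\mathcal E_{p,q}$, then $(2\pi p/q,\kappa)$ is admissible.
\end{prop}

\begin{proof}
Write $u(x)=\sum_{r=0}^{q-1}e^{irx}u_r(\theta)$ with $\theta=qx$. This
identifies $L^2(\T)$ with $L^2(\T;\C^q)$, and
$N=-iq\partial_\theta+N_0$ with $N_0=\diag(0,\dots,q-1)$. The operator $W$
becomes multiplication by a smooth periodic unitary matrix $W(\theta)$, similar
to $F\Delta(w)$. With $b=q\beta$ and $(\tau_bu)(\theta)=u(\theta-b)$,
\[
U=\tau_bM,\qquad M(\theta,b)=e^{-ibN_0/q}W(\theta).
\]
Conjugating $U$ by a unitary matrix function $Y$ replaces $M$ by
\[
M^Y(\theta)=Y(\theta+b)^*M(\theta)Y(\theta).
\]

\emph{The bands do not wind.} By Proposition \ref{simple}, the eigenvalues of
$W(\theta)$ are $e^{-i\varphi_j(\theta)}$, where the $\varphi_j$, $j\in\Z$, are
smooth on $\R$, strictly increasing in $j$, and satisfy
$\varphi_{j+q}=\varphi_j+2\pi$. There is an integer $l$ such that
$\varphi_j(\theta+2\pi)=\varphi_{j+l}(\theta)$ for all $j$. So
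$\varphi_1+\dots+\varphi_q$ increases by $2\pi l$ over a period. But
$\det W(\theta)=\det F$ is constant because $\sum_j\nu_j=0$. Hence $l=0$.
Complex line bundles over a circle are trivial, so a smooth periodic unitary
$Y_1$ satisfies $Y_1^*WY_1=e^{-i\Phi}$, with
$\Phi=\diag(\varphi_1,\dots,\varphi_q)$ periodic.

\emph{Decoupling the bands.} We construct a unitary $Y_k(\theta,b)$ and a real
diagonal $\Phi_k(\theta,b)$, smooth near $b=0$ and periodic in $\theta$, with
$\Phi_k(\theta,0)=\Phi(\theta)$ and
\[
M^{Y_k}=e^{-i\Phi_k}\bigl(1+ib^kR_k(\theta)+O(b^{k+1})\bigr).
\]
The matrix $R_k$ is hermitian by unitarity. The case $k=1$ holds with
$\Phi_1=\Phi$. If $G(\theta)$ is hermitian, replacing $Y_k$ by $Y_ke^{ib^kG}$
replaces $R_k$ by $R_k+G-e^{i\Phi}Ge^{-i\Phi}$. The choice $G_{jj}=0$ and
\[
G_{jl}=-\frac{(R_k)_{jl}}{1-e^{i(\varphi_j-\varphi_l)}}\qquad(j\ne l)
\]
removes the off-diagonal part. We absorb the diagonal part by setting
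$\Phi_{k+1}=\Phi_k-b^k\diag R_k$.

\emph{Averaging each band.} Let $\bar\Phi_k$ be the mean of $\Phi_k$ in
$\theta$, and let $\mathcal T_k$ be the Taylor polynomial of degree $k$ of
$y/(e^y-1)$. The periodic real diagonal matrix
$\Psi=-\mathcal T_k(b\partial_\theta)\,\partial_\theta^{-1}(\Phi_k-\bar\Phi_k)$
satisfies
\[
b^{-1}\bigl(\Psi(\theta+b)-\Psi(\theta)\bigr)+\Phi_k-\bar\Phi_k=O(b^k).
\]
With $Y=Y_ke^{i\Psi/b}$ we obtain
$Y^*UY=\tau_be^{-i\bar\Phi_k}+O(b^k)$ in operator norm.

The operator $\tau_be^{-i\bar\Phi_k}$ commutes with $\one_{[0,\infty)}$. So
$A=Y\one_{[0,\infty)}Y^*$ satisfies $\|[U,A]\|=O(b^k)$. Since
$\partial_\theta^jY=O(b^{-j})$, the $l$-th Fourier coefficient of $Y$ is
$O((b|l|)^{-j})$ for every $j$. For $\varepsilon\le\beta\le2\varepsilon$ this
gives
\[
\|A\one_{n<-\varepsilon^{-2}}\|+\|(1-A)\one_{n>\varepsilon^{-2}}\|
=O(\varepsilon^\infty).
\]
Take $k=601$ and $\varepsilon$ small, and apply Lemma \ref{open}(b).
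\end{proof}

\section{Barriers at all scales}\label{sec:it}

\subsection{The Newton step}

Given an integer $L$, put
\[
M=\lfloor L^{1/4}\rfloor,\qquad L'=3ML,\qquad
I_i=[(3i+1)L,(3i+2)L)\quad(0\le i<M).
\]
In the next lemma all implied constants are absolute.

\begin{lem}\label{newton}
Let $L>\max(L_*,6|\kappa|)$ and $e^{-L/4}\le\delta\le L^{-100}$, and put
$\eta=\delta^{1/4}$. Suppose that four of the intervals $I_i$ contain
$\delta$-barriers and that $\beta\notin\mathcal W(L',\eta)$. If $L_*$ is large
enough, then $[0,L')$ contains a $\delta^{3/2}$-barrier.
\end{lem}

\begin{proof}
Let $P_1\ge P_2\ge P_3\ge P_4$ be the barriers, in the intervals of indices
$i_1<i_2<i_3<i_4$, and let $B_j=P_j-P_{j+1}$. The ranges of $B_1$ and $B_3$ are
supported at distance $>L$ from the complements of
\[
J=[3i_1L,3(i_2+1)L)\quad\text{and}\quad J'=[3i_3L,3(i_4+1)L)
\]
respectively. These two intervals are disjoint. By Lemmas \ref{sep}(a) and
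\ref{block}, the spectra of $V_{B_1}$ and $V_{B_3}$ are at distance at least
$\eta/2$.

We have no such information on the middle block, so we split it. Let $B'$ be
the spectral projector of $V_{B_2}$ for the eigenvalues within $\eta/4$ of the
spectrum of $V_{B_1}$, and let $B''=B_2-B'$. Then \eqref{VB} holds for $B'$ and
$B''$, with the restrictions of $V_{B_2}$. In each of the four pairs
\begin{equation}\label{pairs}
(Q,Q')=(B_1,B''),\ (B'',B_1),\ (B',B_3),\ (B_3,B'),
\end{equation}
the spectra of $V_Q$ and $V_{Q'}$ are at distance at least $\eta/4$. Define
\[
P=B''+B_3+P_4,\qquad\text{so that}\qquad P^\perp=(1-P_1)+B_1+B' .
\]

Expand $[U,P]=P^\perp UP-PUP^\perp$ according to these sums. The terms between
$B'$ and $B''$ are $O(\delta^2)$ by \eqref{VB}. The terms between $1-P_1$ and
$P$, between $B_1$ and $B_3+P_4$, and between $B'$ and $P_4$ connect sites at
distance $>2L$. By Lemma \ref{local} they are $O(e^{-L})=O(\delta^2)$. Thus
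\[
[U,P]=\sum Q[U,P]Q'+O(\delta^2),
\]
where the sum runs over \eqref{pairs}. Each term of this sum crosses $P_2$ or
$P_3$, so it has norm at most $\delta$.

For each pair solve $V_QX-XV_{Q'}=-Q[U,P]Q'$ with $X=QXQ'$. By \eqref{hom},
$\|X\|\le4\sqrt{L'}\,\delta/\eta$. By \eqref{VB},
\[
[U,X]=-Q[U,P]Q'+O(\delta\|X\|).
\]
Therefore $A_0=P+\sum X$ satisfies $\|[U,A_0]\|=O(\sqrt{L'}\,\delta^{7/4})$.
Since $U$ is unitary, $A_0^*$ and $A=\frac12(A_0+A_0^*)$ satisfy the same
bound. The operator $A$ vanishes on $n<0$ and is the identity on $n\ge L'$.
Lemma \ref{round} gives a barrier with constant $O(L'^{3/2}\delta^{7/4})$. This
is at most $\delta^{3/2}$, because $L'^{3/2}=O(L^2)$ and
$\delta^{1/4}\le L^{-25}$.
\end{proof}

\subsection{Iteration}

We shall use the condition
\begin{equation}\label{dio}
\dist(2\alpha l,2\pi\Z)\ge c\,l^{-2}\quad\text{for some $c>0$ and all $l\ge1$},
\end{equation}
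which holds for almost every $\alpha$.

\begin{thm}[Barriers at all scales]\label{all}
Let $(\alpha,\kappa)$ be admissible and let $\alpha$ satisfy \eqref{dio}. There
is a function $\delta(R)=O(R^{-\infty})$ such that, for every $\beta$, every
interval of $R$ sites contains a $\delta(R)$-barrier.
\end{thm}

\begin{proof}
Take $L_0$ from Definition \ref{adm}, and set
\[
\delta_0=L_0^{-100},\qquad M_k=\lfloor L_k^{1/4}\rfloor,\qquad
L_{k+1}=3M_kL_k,\qquad\delta_{k+1}=\delta_k^{3/2}.
\]
If $L_*$ is large, then $L_k^{5/4}\le L_{k+1}\le L_k^{4/3}$, and by induction
\begin{equation}\label{scales}
e^{-L_k/4}\le\delta_k\le L_k^{-100(9/8)^k}.
\end{equation}

We construct sets $\mathcal G_k\subset\T$ such that $[0,L_k)$ contains a
$\delta_k$-barrier whenever $\beta\in\mathcal G_k$. Let $\mathcal G_0$ be the
arc of Definition \ref{adm}. Given $\mathcal G_k$, put
\begin{align*}
n_k(\beta)&=\#\{0\le i<M_k:\ \beta+2\alpha(3i+1)L_k\in\mathcal G_k\},\\
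\mathcal G_{k+1}&=\{n_k\ge4\}\setminus\mathcal W(L_{k+1},\delta_k^{1/4}).
\end{align*}
By \eqref{cov} and Lemma \ref{newton}, $\mathcal G_{k+1}$ has the required
property.

These sets keep a positive measure. Indeed,
\[
M_k|\mathcal G_k|=\int_\T n_k\le M_k\,|\{n_k\ge4\}|+6\pi ,
\]
and $|\mathcal W(L_{k+1},\delta_k^{1/4})|\le2\pi L_{k+1}^7L_k^{-25}$. So
$|\mathcal G_{k+1}|\ge|\mathcal G_k|-CL_k^{-1/4}$ with $C$ absolute. For $L_*$
large, summation gives $|\mathcal G_k|\ge\frac12L_0^{-1/5}$ for all $k$.

They also have few components. If $\mathcal G_k$ has at most $L_k^8$ boundary
points, then $\mathcal G_{k+1}$ has at most
$M_kL_k^8+4L_{k+1}^7\le L_{k+1}^8$. Consequently $\mathcal G_k$ contains an arc
of length $L_k^{-9}$. We now fix $L_*$ so that all of the above holds.

Only at this point do we use \eqref{dio}. By Dirichlet's theorem, for each
$Q\ge1$ there is a reduced fraction with denominator $l\le Q$ within $1/(lQ)$
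of $\alpha/\pi$. Condition \eqref{dio} forces $l\ge c'\sqrt Q$. Hence any $Q$
consecutive points of the sequence $\beta+2\alpha m$ are $O(Q^{-1/2})$-dense in
$\T$. By \eqref{cov}, every interval of at least $C'L_k^{18}$ sites contains a
$\delta_k$-barrier, with $C'$ independent of $k$ and $\beta$.

For large $R$, let $k$ be maximal with $C'L_k^{18}\le R$, and put
$\delta(R)=\delta_k$. Then $R\le C'L_k^{24}$, and \eqref{scales} gives
$\delta(R)=O(R^{-\infty})$. For the remaining values of $R$ take
$\delta(R)=1$.
\end{proof}

\section{Application: localization}\label{sec:loc}

Define
\[
\mathcal O_K=\{\hbar>0:\ (\hbar/2,K/\hbar)\text{ is admissible}\}.
\]
This set is open by Lemma \ref{open}(a). Fix $K$ and $\vartheta$. In the next
two propositions, $\hbar\in\mathcal O_K$ is such that $\alpha=\hbar/2$
satisfies \eqref{dio} and the conclusion of Lemma \ref{sep}(b) holds. This
excludes only a null set. The letter $m$ denotes a large power of two.

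\subsection{Bounds for all times}

\begin{prop}\label{L1}
Property \emph{(L1)} holds, and $U$ has an orthonormal basis of $C^\infty$
eigenvectors.
\end{prop}

\begin{proof}
We use the barriers of Theorem \ref{all}. Let $Q$ be the block between barriers
in $[-3m,-2m)$ and $(2m,3m]$. Let $B$ be the block between barriers in
$[6m,7m)$ and $(14m,15m]$. Apply Lemma \ref{block} with the intervals
$[-4m,4m]$ and $[5m,16m]$. By Lemma \ref{sep}(b), the spectra of $V_Q$ and
$V_B$ are at distance at least $\frac12m^{-5}$.

For any $t\in\Z$, the operator $X=BU^tQ$ satisfies
\[
V_BX-XV_Q=(V_B-BU)U^tQ+BU^t(UQ-V_Q),
\]
because $U^t$ commutes with $U$. The right side has norm at most $8\delta(m)$.
By \eqref{hom}, $\|X\|=O(m^{-\infty})$ \emph{uniformly in $t$}. The same
argument applies to negative momenta. Since $B\ge\one_{[7m,14m]}$ and
$Q\ge\one_{[-2m,2m]}$, we get
\[
\|\one_{7m\le|n|\le14m}U^tu\|\le\|\one_{|n|>2m}u\|+O(m^{-\infty})\|u\| .
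\]
For $s>0$, multiply by $m^s$, square, and sum over the powers of two. This
gives $\|U^tu\|_{H^s}\le C_s\|u\|_{H^s}$.

The orbit of each $e_n$ is therefore precompact in $L^2$, so $U$ has pure point
spectrum. The projector on the eigenspace of $z$ is the strong limit of the
Ces\`aro means of $z^{-t}U^t$. It is thus bounded on every $H^s$. Smooth
vectors are then dense in each eigenspace, and the Gram--Schmidt process gives
the basis.
\end{proof}

\subsection{Exponential decay}

\begin{prop}\label{L2}
There is $\gamma>0$ such that every $C^\infty$ eigenvector $\psi$ of $U$
satisfies $|\psi_n|\le C_\psi e^{-\gamma|n|}$.
\end{prop}

\begin{proof}
Let $U\psi=z\psi$ and $\|\psi\|=1$. The letter $R$ denotes a power of two with
$R\ge R_0$, where $R_0$ is a large power of two independent of $\psi$ and $z$.
Call $(n,R)$ \emph{regular} if
\[
\dist\bigl(z,\sigma(U_{[n-3R,n+3R]})\bigr)\ge R^{-300},
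\]
and \emph{singular} otherwise. We work in $I=[6m,24m]$. Negative momenta are
treated in the same way.

\smallskip\noindent$\bullet$ \emph{If $(n,R)$ is regular, then}
\begin{equation}\label{sub}
|\psi_n|\le\tfrac14\sup_{n'}|\psi_{n'}|\,e^{-(|n'-n|-3R)_+/4}.
\end{equation}
Let $B$ be the block between barriers in $[n-2R,n-R)$ and $(n+R,n+2R]$. By
Lemma \ref{block}, $z$ is at distance at least $\frac12R^{-300}$ from the
spectrum of $V_B$. Since $Be_n=e_n$ and $(V_B-z)B\psi=(V_B-BU)\psi$,
\[
|\psi_n|\le\|B\psi\|\le2R^{300}\|(V_B-BU)\psi\| .
\]
The operator $V_B-BU$ has norm at most $4\delta(R)$. If $|n'-n|>3R$, it maps
$e_{n'}$ to a vector of norm at most $e^{-(|n'-n|-2R-1)/2}$, by Lemma
\ref{local}. So $|\psi_n|$ is at most $CR^{301}(\delta(R)+e^{-R/2})$ times the
supremum in \eqref{sub}. This proves \eqref{sub} for $R_0$ large.

\smallskip\noindent$\bullet$ \emph{If $R^{44}\le m$, then $(n,R)$ is singular
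for at most $CmR^{-4}$ sites $n\in I$, with $C$ independent of $z$.}
Cover $I$ by consecutive pieces of $R^5$ sites. Call a piece bad if it contains
two singular sites at distance $>6R$. The other pieces contain $O(mR^{-4})$
singular sites in total. If a bad piece starts at $a+3R$, then \eqref{cov} and
Lemma \ref{sep}(a) give
\[
\beta+2\alpha a\in\mathcal W(2R^5,2R^{-300}).
\]
This set consists of $O(R^{35})$ arcs of length $O(R^{-300})$. By \eqref{dio},
two values of $a$ that fall in the same arc differ by at least $cR^{150}$. The
bad pieces thus contain $O(R^{40}(1+mR^{-150}))=O(mR^{-4})$ sites.

\smallskip\noindent$\bullet$ \emph{Let $R_m$ be the largest power of two with
$R_m^{44}\le m$. For large $m$, $(n,R_m)$ is regular for every $n\in I$.}
Since $\psi$ is smooth, Lemma \ref{local} applied to $\one_{|n|\le3m}\psi$
shows that $z$ is within $O(m^{-\infty})$ of $\sigma(U_{[-4m,4m]})$. We
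conclude by Lemma \ref{sep}(b), because $R_m^{-300}=O(m^{-6})$.

\smallskip
For $n\in I$, let $R(n)\in[R_0,R_m]$ be the least $R$ for which $(n,R)$ is
regular. Let $Z$ be the union of the intervals $[n-3R(n),n+3R(n)]$ with
$R(n)>R_0$. For such $n$ the pair $(n,R(n)/2)$ is singular. Hence, for $R_0$
large,
\[
\#Z\le Cm\sum_{R\ge R_0}R^{-3}\le m .
\]
With $\gamma_0=1/(6R_0)$, define on $\Z$ the weight
\[
\rho(n)=\gamma_0\min\bigl\{\#([6m,n]\setminus Z),\ \#([n,24m]\setminus Z)\bigr\}.
\]
It vanishes outside $I$, is $\gamma_0$-Lipschitz, and is constant on every
interval contained in $Z$. For $n\in I$ and any $n'$ we therefore have
\[
\rho(n)-\rho(n')\le\tfrac12+\tfrac14\bigl(|n'-n|-3R(n)\bigr)_+ .
\]
By \eqref{sub}, $e^{\rho(n)}|\psi_n|\le\frac{\sqrt e}4\sup e^\rho|\psi|$ for
$n\in I$. The supremum is thus attained outside $I$, and is at most $1$.
Finally, $\rho(n)\ge\gamma_0m\ge\gamma_0n/16$ for $8m\le n\le16m$. These
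intervals cover all large $n$, so $\gamma=\gamma_0/16$ works.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Propositions \ref{L1} and \ref{L2}, for every $\vartheta$ the operator
\eqref{rotor} is localized for almost every $\hbar\in\mathcal O_K$.

Part (i) is Proposition \ref{kam}.

For (ii), we use the classical invariant curve theorem \cite{LM}. Let
$\omega/2\pi$ be the golden mean. There is $K_0>0$ such that, for $|K|\le K_0$,
equation \eqref{circle} has a real-analytic solution with $f(\theta)-\theta$
periodic and uniformly bounded in a fixed complex strip, and with
$f'\ge\frac12$ on $\R$. Proposition \ref{kam} gives one $\hbar_0>0$ with
$(0,\hbar_0)\subset\mathcal O_K$ for all these $K$. If moreover
$|K|<\kappa_*\hbar_0$, then $[\hbar_0,\infty)\subset\mathcal O_K$ by Lemma
\ref{open}(a).

For (iii), let $K$ lie outside the countable set
\[
\bigcup_{p,q}\frac{4\pi p}q\,\mathcal E_{p,q},
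\]
where $q$ runs over the odd primes and $p\ge1$ over the integers not divisible
by $q$. By Proposition \ref{res}, $\mathcal O_K$ contains all the numbers
$4\pi p/q$, and these are dense in $(0,\infty)$. \qed

\end{document}
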